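\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp weak type bounds for Christ--Journ\'e commutators]{Sharp weak type bounds for Christ--Journ\'e commutators with unbounded symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Christ--Journ\'e commutator of order $n$ on $\R^d$ is shown to satisfy a weak type inequality on $L^1$ when its symbols lie in $L^p$, $p>d$, or in $L^{d,1}$. This holds for $n\le d$, and for every $n$ in the plane, and the condition on the symbols is sharp. The planar case rests on a maximal theorem for $N$ pencils of lines. For bounded symbols we find the optimal dependence on the H\"older exponent of the kernel.
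\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, $0<\eps\le 1$, and let $K$ be a measurable function on $\R^d\setminus\{0\}$ with
\begin{gather}
|K(x)|\le A|x|^{-d},\qquad \sup_{0<r_1<r_2}\Big|\int_{r_1<|x|<r_2}K(x)\,dx\Big|\le A,\label{size}\\
|K(tx)-K(x)|\le A(t-1)^\eps|x|^{-d},\qquad 1\le t\le 2.\label{reg}
\end{gather}
These conditions hold for the usual Calder\'on--Zygmund convolution kernels, but they impose no regularity in the angular variables. Put $m_{x,y}a=\int_0^1a(sx+(1-s)y)\,ds$. The Christ--Journ\'e commutator of order $n\ge 1$, in truncated form, is
\[
T[a_1,\dots,a_n]f(x)=\int_{r_1<|x-y|<r_2}K(x-y)\Big(\prod_{i=1}^n m_{x,y}a_i\Big)f(y)\,dy .
\]
We work with bounded, compactly supported functions. All estimates are uniform in $0<r_1<r_2<\infty$, so by Fatou's lemma they pass to principal values.

We ask which symbols can be allowed when $f$ is controlled only in $L^1$. Call a space $X$ \emph{admissible with exponent $p$} if either $X=L^p(\R^d)$ with $d<p\le\infty$, or $X$ is the Lorentz space $L^{d,1}(\R^d)$ and $p=d$.

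\begin{theorem}\label{main}
Let $X_1,\dots,X_n$ be admissible with exponents $p_1,\dots,p_n$, and let $1/r=1+\sum_i1/p_i$. Suppose that
\begin{equation}\label{range}
d=2\qquad\text{or}\qquad \textstyle\sum_i 1/p_i\le 1;
\end{equation}
the second condition is automatic if $n\le d$. Then
\begin{equation}\label{mainineq}
\big\|T[a_1,\dots,a_n]f\big\|_{L^{r,\infty}}\le CA\,\|f\|_{1}\prod_{i=1}^n\|a_i\|_{X_i},
\end{equation}
with $C$ depending only on $d,n,\eps$ and the exponents. The same holds if $L^1,X_1,\dots,X_n$ are assigned to $f,a_1,\dots,a_n$ in any other order. If all $X_i=L^\infty$, one can take $C=C_{d,n}\,\eps^{-1}$.
\end{theorem}

The conditions on the spaces and the constant $\eps^{-1}$ are both sharp (see \S\ref{examples}). Inequality \eqref{mainineq} fails if one $X_i$ is replaced by $L^p$ with $p\le d$, or by $L^{d,q}$ with $q>1$. The factor $\eps^{-1}$ is needed even for constant symbols. We do not know whether \eqref{range} can be dropped; this would imply the Nikodym maximal conjecture in all dimensions (see \S\ref{open}).

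Christ and Journ\'e \cite{CJ} proved $L^p$ bounds, $1<p<\infty$, for bounded symbols. Seeger, Smart and Street \cite{SSS} allowed $a_i\in L^{p_i}$ when $f\in L^p$, $p>1$, and the target exponent is at least one. The weak type $(1,1)$ inequality for $n=1$ is due to Grafakos and Honz\'ik \cite{GH} in the plane and to Seeger \cite{S2} in all dimensions, with constant $C_d\,\eps^{-1}\log(2/\eps)$. Lai \cite{L2} recently extended it to all orders, and Bhojak, Kundu and Shrivastava \cite{BKS} treated maximal truncations. These endpoint results all concern bounded symbols. For kernels without angular regularity see \cite{Ho,DL,LLS}.

The closest result with unbounded symbols is Lai's version of \eqref{mainineq} for Calder\'on commutators \cite{L1}. There the segment averages are difference quotients of Sobolev functions, which are bounded, uniformly in $y$, by a maximal function of $x$. For general $a\in L^p$, $p<\infty$, no such bound exists, because of Nikodym sets.

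To exploit cancellation we use the microlocal decomposition of Seeger \cite{S1,S2}. As in \cite{L2} it serves to replace the symbols by smooth functions, and Lemma \ref{bessel} below is a variant of \cite[Lemma 5.1]{L2}. The additional difficulty lies in the large values of the symbols. If $\sum1/p_i>1$, the product of the segment averages need not be locally integrable, and a set of points $x$ must be removed. In the plane this is done by the following theorem.

\begin{theorem}\label{pencils}
Let $N\ge2$, and let $\cB$ be a finite family of discs in $\R^2$ with distinct centres, such that no point lies in more than $N$ of the dilates $200B$. Let $\cM h(x)$ be the maximum, over $B\in\cB$ containing $x$, of the average of $|h|$ over the diameter of $B$ through $x$ (and zero if there is no such $B$). If $X$ is admissible with exponent $p$, then
\[
\|\cM h\|_{L^{p,\infty}}\le C_p(\log N)^3\|h\|_X .
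\]
\end{theorem}

This is an analogue, for pencils with arbitrary centres, of Katz's theorem on $N$ directions \cite{Ka}. The proof uses C\'ordoba's $L^2$ method \cite{Co}, and the idea from \cite{Ka,ASV} of comparing two families of segments with a direction that separates them. Pencils have no natural order, and we substitute the point location scheme of Dobkin and Lipton \cite{DoL}, applied in the space of lines.

\medskip
\noindent{\it Notation.} Constants $C,c>0$, and those implicit in $\lc$ and $\approx$, may depend on $d$, $n$, the exponents, and the parameters $\eta$, $q$ of \S\ref{reductions}. They depend on $\eps$ only through $\eta$, which is not used for bounded symbols. We write $M$ for the uncentred Hardy--Littlewood maximal operator and $2^{L(Q)}$ for the sidelength of a cube $Q$. Fix a Schwartz function $\Phi$ with $\widehat\Phi(\xi)=1$ for $|\xi|\le1$ and $\widehat\Phi(\xi)=0$ for $|\xi|\ge2$. For $j\in\R$, the operator $P_j$ has multiplier $\widehat\Phi(2^j\xi)$.

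\medskip
\noindent{\it This paper.} In \S\ref{reductions}, Theorem \ref{main} is deduced from four propositions. Three of them hold in every dimension and are proved in \S\ref{secL2} and \S\ref{secsmooth}. Theorem \ref{pencils} is proved in \S\ref{secpencils}, and the fourth proposition is derived from it in \S\ref{secmoments}. Examples and questions follow in \S\ref{examples} and \S\ref{open}.

\section{Reductions and auxiliary estimates}\label{reductions}

Let $A=1$. Write $f_0=f$, $f_i=a_i$, and let $\Lambda(f_0,\dots,f_{n+1})$ be the integral of $T[a_1,\dots,a_n]f$ against $f_{n+1}$. Let $K_j$ be the restriction of the truncated kernel to $2^{j-1}<|x|\le2^j$, and let $\Lambda=\sum_j\Lambda_j$ be the corresponding finite sum. For $\theta\in S^{d-1}$ and $t\in\R^{n+2}$ put $u=t_{n+1}-t_0$ and
\[
\kappa_j(\theta,t)=2^{jd}K_j(2^ju\theta)\,u^{d-1-n}\prod_{i=1}^n\one_{\{t_0<t_i<t_{n+1}\}} .
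\]
For every index $\iota\in\{0,\dots,n+1\}$ we have $\Lambda_j=\int f_\iota G_j$, where
\begin{equation}\label{Gj}
G_j(y)=\int_{S^{d-1}}\int_{\{t_\iota=0\}}\kappa_j(\theta,t)\prod_{i\ne\iota}f_i(y+2^jt_i\theta)\,dt\,d\theta .
\end{equation}
For $\iota=0$ this is integration in polar coordinates. The other cases follow by translating $y$ in the direction $\theta$, since $\kappa_j$ depends only on the differences of the $t_i$.

On $\{t_\iota=0\}$ the function $\kappa_j(\theta,\cdot)$ is $O(1)$ and is supported in $[-1,1]^{n+1}$. By \eqref{reg} it is a H\"older function times the indicator of a convex set, so
\begin{equation}\label{holder}
\|\kappa_j(\theta,\cdot+v)-\kappa_j(\theta,\cdot)\|_{L^1(\R^{n+1})}\lc|v|^\eps .
\end{equation}
Thus the $n+2$ functions play the same role. The following is the Christ--Journ\'e theorem for our class of kernels, with the constant that we need.

\begin{proposition}\label{L2}
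For any two distinct indices $\iota,\iota'$,
\[
|\Lambda(f_0,\dots,f_{n+1})|\lc\eps^{-1}\|f_\iota\|_2\|f_{\iota'}\|_2\prod_{i\ne\iota,\iota'}\|f_i\|_\infty .
\]
\end{proposition}

\subsection*{Averages over lines}
Let $X$ be admissible with exponent $p$. For a ball $B$ put $\|h\|_{X,B}=|B|^{-1/p}\|h\one_B\|_X$, and define
\[
M_Xh(x)=\sup_{B\ni x}\|h\|_{X,B},\qquad \cA_jh(y,\theta)=\int_{-1}^1|h(y+2^jt\theta)|\,dt .
\]
Then
\begin{align}
\|\cA_jh(y,\cdot)\|_{L^p(S^{d-1})}&\lc\|h\|_{X,B(y,2^j)},\label{bush}\\
\|M_Xh\|_{L^{p,\infty}}&\lc\|h\|_X.\label{MX}
\end{align}
For $p>d$, \eqref{bush} is H\"older's inequality with respect to $|t|^{d-1}dt$. For $L^{d,1}$ it suffices to test on indicator functions and to use $|J|^d\lc\int_J|t|^{d-1}dt$ for $J\subset\R$. Inequality \eqref{MX} follows from the Vitali lemma, since for $p<\infty$ and disjoint balls $\sum_k\|h\one_{B_k}\|_X^p\lc\|h\|_X^p$; compare \cite{St1}.

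In the next three propositions $Q$ ranges over a family of disjoint dyadic cubes whose union $\Omega$ has measure $O(1)$, and $s\ge0$ is an integer. \emph{In a sum over $Q$ we always put $j=L(Q)+s$.} Let $B_Q$ be the ball of radius $5d\,2^j$ concentric with $Q$.

\begin{proposition}\label{oscprop}
Suppose that $|f_i|\le1$ for $i\ne\iota$, and that one of these functions is supported in a set $F$ with $|F|\le1$. Then
\[
\sum_Q|Q|\osc_Q G_j\lc2^{-\eps s/(100d)},\qquad\text{where }\ \osc_Q G=\sup_{y,y'\in Q}|G(y)-G(y')|.
\]
\end{proposition}

\begin{proposition}\label{large}
Let $X$ be admissible with exponent $p<\infty$, let $\|h\|_X\le1$ and $0<\eta\le1$. Then $h^s=h\one_{\{|h|>2^{\eta s}\}}$ satisfies
\[
\sum_Q|Q|\sup_{y\in Q}\|\cA_jh^s(y,\cdot)\|_{L^p(S^{d-1})}\lc2^{-cs}.
\]
\end{proposition}

\begin{proposition}\label{moments}
Let $d=2$, let $X$ and $h$ be as in Proposition \ref{large}, and let $2\le q<\infty$. Let $\mu$ be an absolutely continuous positive measure with $\mu(Q)\lc|Q|$ for all $Q$. Put
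\[
U_sh(x)=\Big(\sum_Q2^{-2j}\int_{Q\cap B(x,2^j)}\cA_jh\big(y,\tfrac{x-y}{|x-y|}\big)^q\,d\mu(y)\Big)^{1/q}.
\]
Then $|\{U_sh>\beta\}|\lc\beta^{-1}$ for all $\beta\ge1$.
\end{proposition}

\subsection*{The bad function}
Fix $\iota\ne\iota'$, and regard $\Lambda$ as an operator $T$ whose output is paired with $f_{\iota'}$. Let $\|f_\iota\|_1\le1$, and let $\|f_i\|_{X_i}\le1$ for the other $n$ inputs, where the $X_i$ are admissible and \eqref{range} holds. Let $I$ be the set of these indices with $p_i<\infty$. By \eqref{MX} the open set
\[
\Omega=\{Mf_\iota>1\}\cup\bigcup_{i\in I}\{M_{X_i}f_i>1\}
\]
has measure $O(1)$. Decompose it into Whitney cubes, with $\operatorname{diam}Q\le\operatorname{dist}(Q,\Omega^c)\le4\operatorname{diam}Q$. Each $B_Q$ meets $\Omega^c$, so \eqref{bush} gives
\begin{equation}\label{local}
\|\cA_jf_i(y,\cdot)\|_{L^{p_i}(S^{d-1})}\lc1,\qquad y\in Q,\quad s\ge0 .
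\end{equation}
We also have the Calder\'on--Zygmund decomposition $f_\iota=g+b$, $b=\sum b_Q$. Here $\|g\|_1+\|g\|_\infty\lc1$, and $b_Q$ is supported in $Q$ with $\int b_Q=0$ and $\|b_Q\|_1\lc|Q|$. Let $Tb$ denote the output when $f_\iota$ is replaced by $b$.

\begin{lemma}\label{bad}
$|\{|Tb|>C\eps^{-1}\}|\lc1$.
\end{lemma}

\begin{proof}
Let $E\supset\Omega$ be a set of measure $O(1)$, to be chosen. It suffices to show that $|\Lambda|\lc\eps^{-1}$, with $b$ in place of $f_\iota$, whenever $|f_{\iota'}|\le\one_F$, $F\subset E^c$ and $|F|\le1$. The function $G_j$ vanishes on $Q$ when $j<L(Q)$, so
\[
\Lambda=\sum_{s\ge0}\sum_Q\int b_Q\,G_j .
\]
If $I$ is empty, take $E=\Omega$ and sum the bounds of Proposition \ref{oscprop}.

Otherwise let $\eta=\eps/(200dn)$, and for each $s$ replace $f_i$ by $f_i-f_i^s$ for $i\in I$. By Proposition \ref{oscprop} the resulting term is $O(2^{n\eta s}2^{-\eps s/(100d)})$, which is summable in $s$. The error is at most a constant times $\sum_{i\in I}\mathcal E_{i,s}$, where
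\[
\mathcal E_{i,s}=\sum_Q\int|b_Q(y)|\int_{S^{d-1}}\cA_jf_i^s\ \cA_j\one_F\prod_{k\in I\setminus\{i\}}\cA_jf_k\ d\theta\,dy .
\]
If $\sum1/p_k\le1$, take $E=\Omega$. H\"older's inequality on the sphere, \eqref{local} and Proposition \ref{large} give $\mathcal E_{i,s}\lc2^{-cs}$.

It remains to treat $d=2$ and $|I|\ge2$. Take $d\mu=|b|\,dy$, $q=3(|I|-1)$, and for a small $\vartheta>0$ let
\[
E=\Omega\cup\bigcup_{s\ge0}\bigcup_{k\in I}\{U_sf_k>2^{\vartheta s}\}.
\]
By Proposition \ref{moments}, $|E|\lc1$. Consider the measure
\[
d\nu(x,y)=\sum_Q2^{-2j}\one_{F\cap B(y,2^j)}(x)\,|b_Q(y)|\,dx\,dy .
\]
Substituting $x=y+2^jt\theta$ in the factor $\cA_j\one_F$, we get
\[
\mathcal E_{i,s}\lc\int\frac{2^j}{|x-y|}\,\cA_jf_i^s\prod_{k\in I\setminus\{i\}}\cA_jf_k\ d\nu ,
\]
with all averages evaluated at $(y,\frac{x-y}{|x-y|})$. By the choice of $E$, each $\cA_jf_k$ has norm at most $2^{\vartheta s}$ in $L^q(\nu)$. By polar coordinates, \eqref{local} and Proposition \ref{large},
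\[
\int\Big(\frac{2^j}{|x-y|}\cA_jf_i^s\Big)^{3/2}d\nu\lc\sum_Q|Q|\sup_{y\in Q}\|\cA_jf_i^s(y,\cdot)\|_{L^{3/2}(S^1)}^{3/2}\lc2^{-cs}.
\]
H\"older's inequality gives $\mathcal E_{i,s}\lc2^{-2cs/3+n\vartheta s}$. Since $c$ does not depend on $\vartheta$, this is summable when $\vartheta$ is small.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
The hypotheses are invariant under $K\mapsto\rho^dK(\rho\,\cdot)$. Hence a weak type inequality with H\"older exponents follows once we know that $|\{|T|>C\}|\lc1$ for all kernels and all inputs of norm at most one.

Let $(\mathrm P_k)$ be the weak type inequality with one input in $L^1$ and the others in admissible spaces, exactly $k$ of which have finite exponent. For $k\ge1$, let $(\mathrm Q_k)$ be the weak type inequality with all inputs in admissible spaces, exactly $k$ of which have finite exponent. In both statements we impose \eqref{range} on the admissible exponents.

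Lemma \ref{bad} for $b$ and Proposition \ref{L2} for $g$ give $(\mathrm P_0)$, with constant $C_{d,n}\eps^{-1}$, for every choice of $\iota$ and $\iota'$. Interpolation with Proposition \ref{L2} and duality then give $(\mathrm Q_1)$. Next, $(\mathrm Q_k)$ implies $(\mathrm P_k)$: apply it with $g\in L^\infty$, and use Lemma \ref{bad} for $b$. Finally, $(\mathrm P_k)$ and $(\mathrm Q_k)$ imply $(\mathrm Q_{k+1})$: split one normalized input $h$ with finite exponent into $h\one_{\{|h|>1\}}$ and $h\one_{\{|h|\le1\}}$, which have norms $O(1)$ in $L^1$ and $L^\infty$ respectively. The theorem follows by induction. \qed

\section{Proof of Proposition \ref{L2}}\label{secL2}

Assume that $\|f_i\|_\infty\le1$ for $i\ne\iota,\iota'$. Put $\tilde\kappa_j=\kappa_j\one_{[0,1]}(t_0)$. Then
\[
\Lambda_j=\iint\int_{\R^{n+2}}\tilde\kappa_j(\theta,t)\prod_{i=0}^{n+1}f_i(y+2^jt_i\theta)\,dt\,d\theta\,dy .
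\]
The function $\tilde\kappa_j(\theta,\cdot)$ is bounded, is supported in $[0,2]^{n+2}$, and satisfies the analogue of \eqref{holder}. So the square integral of its Fourier transform outside the ball of radius $R\ge 1$ is $O(R^{-\eps})$. With $\tau=\eps/8$, it follows that
\begin{equation}\label{sob}
\|\tilde\kappa_j(\theta,\cdot)\|_{H^{2\tau}}^2\lc1+\int_1^\infty\tau R^{4\tau-1-\eps}\,dR\lc1 .
\end{equation}

Let $\chi\in C_c^\infty(-3,3)$ equal $1$ on $[0,2]$, and put
\[
\beta_jh(y,\theta)=\big\|\chi(t)\,[h(y+2^jt\theta)-P_jh(y)]\big\|_{H^{-\tau}(dt)}.
\]
We have $\int_{S^{d-1}}\|\chi(t)[e^{it\inn\xi\theta}-\widehat\Phi(\xi)]\|_{H^{-\tau}}^2d\theta\lc\min(|\xi|^2,|\xi|^{-2\tau})$. By Plancherel's theorem,
\begin{equation}\label{sq1}
\sum_j\iint(\beta_jh)^2\,d\theta\,dy\lc\eps^{-1}\|h\|_2^2 .
\end{equation}
Let $\|h\|_\infty\le1$ and let $R$ be a cube. Apply \eqref{sq1} to the restriction of $h$ to $10R$. The rest of $h$ contributes $O(2^{j-L(R)})$ to $\beta_jh$ on $R$ when $j\le L(R)$. Hence $\sum_{j\le L(R)}\int_R\int(\beta_jh)^2\,d\theta\,dy\lc\eps^{-1}|R|$, and Carleson's embedding theorem \cite[Ch.~II]{St2} gives
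\begin{equation}\label{sq2}
\sum_j\iint(\beta_jh)^2|P_jf|^2\,d\theta\,dy\lc\eps^{-1}\|h\|_\infty^2\|f\|_2^2 .
\end{equation}

Now write each factor in $\Lambda_j$ as
\[
P_jf_i(y)+[f_i(y+2^jt_i\theta)-P_jf_i(y)]
\]
and expand the product. Consider a term in which the bracket is chosen for $i\in I$, where $|I|\ge2$. Pick distinct $k,k'\in I$ with $I\cap\{\iota,\iota'\}\subset\{k,k'\}$. By \eqref{sob} and the Cauchy--Schwarz inequality on the Fourier side, the $t$-integral is bounded by a constant times
\[
\beta_jf_k\ \beta_jf_{k'}\prod_{i\in\{\iota,\iota'\}\setminus I}|P_jf_i| .
\]
The number of factors in the last product equals the number of indices among $k,k'$ that are not in $\{\iota,\iota'\}$. So the Cauchy--Schwarz inequality, \eqref{sq1} and \eqref{sq2} bound the sum over $j$ by $C\eps^{-1}\|f_\iota\|_2\|f_{\iota'}\|_2$.

The terms with at most one bracket add up to a multiplier form. Its symbol on $\{\xi_0+\dots+\xi_{n+1}=0\}$ is $m(\xi)=\sum_jm_j(2^j\xi)$, where
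\[
m_j(\xi)=\prod_i\widehat\Phi(\xi_i)\int K_j+\sum_k\prod_{i\ne k}\widehat\Phi(\xi_i)\iint\tilde\kappa_j\,[e^{it_k\inn{\xi_k}\theta}-\widehat\Phi(\xi_k)]\,dt\,d\theta .
\]
On this subspace the $m_j$ form a bounded subset of $C_c^\infty$, and $m_j(0)=\int K_j$ has bounded partial sums by \eqref{size}. Thus $|\partial^\alpha m(\xi)|\le C_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$. By the Coifman--Meyer theorem \cite{CM,GT}, such a multiplier maps $L^2\times L^\infty\times\dots\times L^\infty$ to $L^2$. \qed

\section{Proofs of Propositions \ref{oscprop} and \ref{large}}\label{secsmooth}

Fix constants $C_0,C_1,\dots$. For $l\ge0$ let $\cF_l$ be the class of smooth $\phi$ supported in $\{2^{-l}\le|t|\le2\}$ with $\|\phi^{(k)}\|_\infty\le C_k2^{lk}$ for all $k$. For $4l\le m\le s$ define
\[
D_Qh=\sup_{y\in Q}\Big(\int_{S^{d-1}}\sup_{\phi\in\cF_l}\Big|\int\phi(t)\,(h-P_{j-m}h)(y+2^jt\theta)\,dt\Big|^2d\theta\Big)^{1/2}.
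\]

\begin{lemma}\label{bessel}
$\sum_Q|Q|\,D_Qh\lc2^{ld-m/8}\|h\|_2$.
\end{lemma}

\begin{proof}
Each $D_Q$ is a continuous seminorm on $L^2$, so we may assume that $h$ is a Schwartz function. Let $\delta=2^{-m/2}$, and let $\nu$ range over a maximal $\delta$-separated subset of the sphere. Let $\zeta\in C_c^\infty(\R)$ equal $1$ on $[-2,2]$, and let $S_\nu$ have multiplier $\zeta(\inn\xi\nu/(\delta|\xi|))$. Each $\xi\neq0$ lies in the support of $O(\delta^{2-d})$ of these multipliers, so
\begin{equation}\label{overlap}
\sum_\nu\|S_\nu h\|_2^2\lc\delta^{2-d}\|h\|_2^2 .
\end{equation}
For $|\theta-\nu|\le\delta$ we split $h=(I-S_\nu)h+S_\nu h$.

The first part contributes $2^{-jd}k(2^{-j}\cdot)*h(y)$ to the $t$-integral, where
\[
\widehat k(\xi)=\widehat\phi(-\inn\xi\theta)\big(1-\widehat\Phi(2^{-m}\xi)\big)\Big(1-\zeta\Big(\frac{\inn\xi\nu}{\delta|\xi|}\Big)\Big).
\]
On the support of $\widehat k$ we have $|\xi|\ge2^m$ and $|\inn\xi\theta|\ge\delta|\xi|$, hence $2^{-l}|\inn\xi\theta|\ge|\xi|^{1/4}$. Every derivative of $\widehat\phi(\omega)$ decays faster than any power of $2^{-l}|\omega|$, and the other two factors have bounded derivatives. So $|\partial^\alpha\widehat k(\xi)|\le C_\alpha|\xi|^{-d-1}$, and $|k(z)|\lc2^{-m}(1+|z|)^{-d-1}$. The contribution to $D_Qh$ is therefore $O(2^{-m}\inf_QMh)$, and $\sum_Q|Q|\inf_QMh\lc\|h\|_2$.

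For the second part, $|(I-P_{j-m})S_\nu h|\lc H_\nu:=M(S_\nu h)$. Let $M_\nu$ be the maximal operator over the translates and dilates of a tube with direction $\nu$, length $1$ and width $\delta$. It is an affine image of $M$, so it is of weak type $(1,1)$ uniformly. For $y\in Q$ the points $y+2^jt\theta$ with $|t|\le2$, $|\theta-\nu|\le\delta$ lie in such a tube of length $O(2^j)$ that contains $Q$. By polar coordinates the contribution to $(D_Qh)^2$ is at most $C2^{ld}\Sigma_Q$, where
\[
\Sigma_Q=\delta^{d-1}\sum_\nu\inf_QM_\nu(H_\nu^2).
\]
Let $\gamma=1-\frac1{2d}$. By Kolmogorov's inequality, H\"older's inequality in $\nu$, and \eqref{overlap},
\begin{align*}
\sum_Q|Q|\,\Sigma_Q^\gamma&\le\delta^{\gamma(d-1)}\sum_\nu\int_\Omega M_\nu(H_\nu^2)^\gamma\lc\delta^{\gamma(d-1)}\sum_\nu\|S_\nu h\|_2^{2\gamma}\\
&\lc\delta^{\gamma-(d-1)(1-\gamma)}\|h\|_2^{2\gamma}=\delta^{1/2}\|h\|_2^{2\gamma}.
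\end{align*}
As $1\le2\gamma\le2$ and $|\Omega|\lc1$, this gives $\sum|Q|\Sigma_Q^{1/2}\lc\delta^{1/4}\|h\|_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{oscprop}]
Take $l=s/(100d)$ and $m=s/2$. First multiply $\kappa_j$ by the indicator of $\{|t_i|\ge2^{1-l}\text{ for all }i\ne\iota\}$, and mollify in $t$ at scale $2^{-l}$. By \eqref{holder} this changes $G_j$ by $O(2^{-\eps l})$. The new kernel belongs to $\cF_l$ in each variable $t_i$, for suitable $C_k$.

Now $|G_j|\lc2^{ld}|F\cap B_Q|/|B_Q|$ on $Q$. So the cubes with $|F\cap B_Q|\le2^{-2ld}|B_Q|$ contribute $O(2^{-ld})$, and we discard them. The remaining balls $B_Q$ lie in $\{M\one_F>2^{-2ld}\}$. Restricting every $f_i$ to this set does not change $G_j$ on the remaining cubes, and it makes $\|f_i\|_2\lc2^{ld}$.

Next replace the $f_i$, one at a time, by $P_{j-m}f_i$. Each step changes $G_j$ on $Q$ by $O(D_Qf_i)$. By Lemma \ref{bessel} the total cost is $O(2^{2ld-m/8})=O(2^{-s/25})$. The resulting function has gradient $O(2^{m-j})$, so its oscillation on $Q$ is $O(2^{-s/2})$.
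\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Take $m=\eta s/(6d)$ and $l=m/(16d)$. By \eqref{bush}, the range $|t|\le2^{1-l}$ contributes $O(2^{-l}\inf_QM_Xh)$ to the norm of $\cA_jh^s(y,\cdot)$. By \eqref{MX} and $p>1$, we have $\sum|Q|\inf_QM_Xh\lc1$.

For the remaining range choose $\phi\in\cF_l$ with $0\le\phi\le1$ and $\phi=1$ on $2^{1-l}\le|t|\le1$. Put $H=|h^s|^{p/2}$. Since $p\ge2$, Jensen's inequality gives
\[
\Big(\int\phi(t)|h^s(y+2^jt\theta)|\,dt\Big)^p\lc\Big(\int\phi(t)H(y+2^jt\theta)\,dt\Big)^2 .
\]
Also $|P_{j-m}H|\lc2^{md}\inf_QMH$ on $B_Q$. So this range contributes at most a constant times $(D_QH+2^{md}\inf_QMH)^{2/p}$ to the norm. We have $\|H\|_2\lc1$ and
\[
\|H\|_{3/2}^{3/2}\le2^{-\eta sp/4}\|h\|_p^p\lc2^{-\eta s/2}.
\]
By Lemma \ref{bessel} and H\"older's inequality, the sum over $Q$ is at most a constant times $(2^{ld-m/8}+2^{md-\eta s/3})^{2/p}\lc2^{-cs}$.
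\end{proof}

\section{Proof of Theorem \ref{pencils}}\label{secpencils}

The case $p=\infty$ is trivial. By interpolation, and since $L^{2,\infty}$ is normable, it suffices to prove
\begin{equation}\label{rwt}
|\{\cM\one_E>\alpha\}|\lc(\log N)^6\alpha^{-2}|E|,\qquad0<\alpha<1 .
\end{equation}
Enlarge the discs so that their radii $\rho_B$ are powers of two. By the usual shifted grid argument, after splitting $\cB$ into $O(1)$ subfamilies, there are squares $R_B$ from a single dyadic grid with $5B\subset R_B\subset100B$. These squares have overlap at most $N$. By symmetry we consider only diameters with slope in $[-1,1]$.

\subsection*{Reduction to an $L^2$ estimate}
Choose disjoint measurable sets $X_B\subset B$ that linearize the maximum. For $x\in X_B$ let $\ell_x$ be the affine function, of slope $\sigma_x\in[-1,1]$, whose graph passes through $x$ and the centre of $B$. Let $u_B$ be the abscissa of the centre, and write $\rho_x=\rho_B$. The average at $x$ is at most
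\begin{equation}\label{avg}
\rho_B^{-1}\int_{|t-u_B|\le\rho_B}h(t,\ell_x(t))\,dt .
\end{equation}
In the coordinates given by the abscissa $t$ and the slope $\sigma$ from the centre, area is $|t-u_B|\,dt\,d\sigma$.

Let $\lambda$ be the power of two with $\lambda\le\min(1,N\alpha)<2\lambda$, and put
\[
J_B=\{t:\lambda\rho_B/(10N)\le|t-u_B|\le\lambda\rho_B\}.
\]
Let $h=\one_E$. The points $t$ closer to $u_B$ than $J_B$ contribute at most $\alpha/5$ to \eqref{avg}. Points farther than $J_B$ occur only if $\lambda<1$. Their contribution has $L^1$ norm at most $C\sum_B\lambda^{-1}|E\cap2B|\lc|E|/\alpha$, which is acceptable in \eqref{rwt}. It remains to show that
\[
\cL h(x)=\rho_B^{-1}\int_{J_B}h(t,\ell_x(t))\,dt,\qquad x\in X_B,
\]
has norm $\|\cL\|\lc(\log N)^3$ on $L^2$. For any $J\subset J_B$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{single}
\int_{X_B}\Big|\rho_B^{-1}\int_Jh(t,\ell_x(t))\,dt\Big|^2dx\lc\int_J\frac{dt}{|t-u_B|}\int_{2B}|h|^2 .
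\end{equation}
For $J=J_B$ the first factor on the right is $O(\log N)$. In particular $\|\cL\|<\infty$.

Order $\cB$ so that larger squares come first. Call $B'$ a \emph{predecessor} of $B$ if it comes earlier and $R_{B'}\supset R_B$; then $\rho_B\lc\rho_{B'}$. The \emph{generation} of $B$ is the number of its predecessors, which is less than $N$. A disc has one predecessor in each earlier generation, and discs of the same generation have disjoint squares.

For each pair of centres fix an \emph{auxiliary point} that lies on the open segment between them and is not a centre. Delete from $J_B$ all points within $N^{-4}\lambda\rho_B$ of the abscissa of an auxiliary point for two predecessors of $B$. Call the remaining set $J_B'$ and the corresponding operator $\cL'$. For $J=J_B\setminus J_B'$ the first factor in \eqref{single} is $O(1/N)$. Summing over $B$ gives
\begin{equation}\label{trim}
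\|\cL\|\le\|\cL'\|+C .
\end{equation}

Fix $g\ge0$ with $\|g\|_2=1$. For a set $X$ put $F_X=\cL^*(g\one_X)$ and $F_X'=\cL'^*(g\one_X)$. Then $0\le F_X'\le F_X$, and $F_{X_B}$ is supported in $2B$.

\subsection*{Lines separated by a point}
Say that two families of lines are \emph{separated by} $z$ if one passes strictly above $z$ and the other strictly below.

\begin{lemma}\label{sep}
Let $S\in\cB$. Let $X^-$ be a subset of the union of the $X_B$ over the predecessors of $S$. Let $X^+$ be a subset of the union of the $X_B$ over $S$ and the discs that $S$ precedes in this sense. Suppose that the lines of $X^-$ and $X^+$ are separated by $z$. Suppose also that $z$ is an auxiliary point for two predecessors of $S$, or lies to the left of all the squares $R_B$. Then
\[
\inn{F_{X^-}}{F'_{X^+}}\lc\log N\ \|F_{X^-}\|_{L^2(R_S)}\,\|g\one_{X^+}\|_2 .
\]
\end{lemma}

\begin{proof}
Move $z$ to the origin. For $x\in X^+\cap X_B$ write $\rho=\rho_B$ and $\ell_x(t)=\sigma_xt+e_x$. Put
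\begin{gather*}
\tau_x(t)=|e_x|\min(1,\lambda\rho/|t|),\\
\tilde J_x=\{t:|t-u_B|\le2\lambda\rho,\ |t|\ge\tfrac12N^{-4}\lambda\rho\},\\
Hh(x)=\frac1\rho\int_{\tilde J_x}\frac1{\tau_x(t)}\int_{|v|\le\tau_x(t)}h(t,\ell_x(t)+v)\,dv\,dt .
\end{gather*}
We shall prove
\begin{equation}\label{twoclaims}
\inn{F_{X^-}}{F'_{X^+}}\lc\int_{R_S}F_{X^-}\,H^*(g\one_{X^+}),\qquad\|H\|_{L^2\to L^2}\lc\log N .
\end{equation}
The lemma then follows from the Cauchy--Schwarz inequality.

Use the slopes from two distinct centres as coordinates. This gives
\[
\inn{F_{X^-}}{F'_{X^+}}=\iint\frac{g(x)g(x')}{\rho_x\rho_{x'}|\sigma_x-\sigma_{x'}|}\,dx\,dx' .
\]
The integral is over those $x\in X^+\cap X_B$ and $x'\in X^-\cap X_{B'}$, for any $B,B'$, whose lines cross at an abscissa $t_*\in J_B'\cap J_{B'}$. For such a pair $e_x$ and $e_{x'}$ have opposite signs, so $|\sigma_x-\sigma_{x'}|\ge|e_x|/|t_*|$. Hence
\[
w_*:=\frac{\tau_x(t_*)}{|\sigma_x-\sigma_{x'}|}\le\min(|t_*|,\lambda\rho).
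\]
Let $|t-t_*|\le w_*/2$. Then $t\in\tilde J_x$ and $\frac23\tau_x(t_*)\le\tau_x(t)\le2\tau_x(t_*)$. Moreover $|\ell_{x'}(t)-\ell_x(t)|\le\tau_x(t)$, and $(t,\ell_{x'}(t))\in3B\subset R_S$. These $t$ fill a subset of $J_{B'}$ of measure at least $cw_*$, because the two components of $J_{B'}$ have length at least $c\lambda\rho$. So if $\cL$ is applied to the kernel of $H$ at $x$, restricted to $R_S$, the value at $x'$ is at least
\[
\frac{c\,w_*}{\rho_{x'}\rho_x\tau_x(t_*)}=\frac{c}{\rho_x\rho_{x'}|\sigma_x-\sigma_{x'}|}.
\]
Integrating against $g(x)g(x')$ proves the first claim in \eqref{twoclaims}.

For the second, let $h\ge0$ and $\tilde h(t,\varphi)=h(t,\varphi t)$. In these coordinates area is $|t|\,dt\,d\varphi$, and $x$ has coordinates $(x_1,\varphi_x)$ with $\varphi_x=\sigma_x+e_x/x_1$. For $\varkappa\ge1$ let $M^\varkappa$ be the one-dimensional operator whose value at a point is the supremum of the averages over intervals whose $\varkappa$-fold dilate contains that point. Since $|\{M^\varkappa u>\beta\}|\lc\varkappa|\{Mu>\beta\}|$, its $L^2$ norm is $O(\varkappa^{1/2})$.

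Cover $\tilde J_x$ by $O(\log N)$ intervals $I$ that meet it, where $I\subset\pm[r,2r]$, the number $r\ge cN^{-4}\lambda\rho$ is dyadic, and $|I|=w:=\min(r,\lambda\rho)$. Each $r$ need only be used $O(1)$ times. On $I$ we have $\tau_x\approx|e_x|w/r$ and $|t-x_1|\le4\rho$. The slopes $(\ell_x(t)+v)/t=\sigma_x+(e_x+v)/t$ lie in an interval $I'$ of length $\approx|e_x|w/r^2$. Therefore $I$ contributes to $Hh(x)$ at most
\begin{equation}\label{piece}
\frac{Cw}\rho\,\frac1{|I||I'|}\iint_{I\times I'}\tilde h,\qquad\text{and}\quad\varphi_x\in\varkappa I'\ \text{ with }\ \varkappa\approx1+\frac{\rho r}{|x_1|w}.
\end{equation}

Suppose first that $|x_1|\ge10\rho$. Then $r\approx|x_1|$, $w=\lambda\rho$, $\varkappa\approx1/\lambda$, and $x_1\in C\lambda^{-1}I$. So \eqref{piece} is dominated by $\lambda$ times the composition of $M^{C/\lambda}$ in the two variables, applied to the restriction of $\tilde h$ to $|t|\approx|x_1|$. This operator has norm $O(1)$.

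Now suppose that $\varsigma\le|x_1|<2\varsigma$, with $\varsigma\le10\rho$ dyadic. Let $V_{r,w}(\varphi)$ be the supremum of the averages of $\tilde h(\cdot,\varphi)$ over subintervals of $\pm[r,2r]$ of length $w$. Then \eqref{piece} is at most $C(w/\rho)M^\varkappa V_{r,w}(\varphi_x)$, with $\varkappa\approx\rho r/(\varsigma w)$. The square integral of this over $\varsigma\le|x_1|<2\varsigma$ is at most
\[
C\varsigma^2\frac{w^2}{\rho^2}\,\varkappa\,\|V_{r,w}\|_2^2\approx\frac\varsigma\rho\,r\,w\,\|V_{r,w}\|_2^2 .
\]
The sum over $\varsigma$ is geometric. For fixed $r$, as $\rho$ varies, $w$ takes each dyadic value below $r$ at most once, and takes the value $r$ at most $O(\log N)$ times. Hardy's inequality for the decreasing rearrangement gives
\[
\sum_ww\,V_{r,w}(\varphi)^2\lc\int_{r\le|t|\le2r}\tilde h(t,\varphi)^2\,dt .
\]
So the sum over $\varsigma,\rho,r$ is $O(\log N\,\|h\|_2^2)$. The Cauchy--Schwarz inequality over the $O(\log N)$ intervals $I$ completes the proof.
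\end{proof}

\subsection*{A search tree}
Fix $S\in\cB$, and let $Y$ be the set of centres of its predecessors. We construct a binary tree of depth $O(\log N)$ whose nodes are sets of nonvertical lines. The two children of a node consist of its lines passing above, respectively below, a point $z$ of the kind allowed in Lemma \ref{sep}. In each leaf, all lines that meet $Y$ do so at the same point.

Take a vertical line $V$ to the left of all the squares. The nonvertical lines through two points of $Y$ cut $V$ into at most $N^2$ open intervals. A binary search, using the endpoints, finds the interval $V_0$ met by a given line. Seen from a point of $V_0$, the points of $Y$ have distinct slopes, and their order $y^1,y^2,\dots$ is the same for all points of $V_0$. The auxiliary point for $y^i,y^{i+1}$ has slope strictly between theirs. A second binary search, using these auxiliary points, completes the tree.

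None of the points used is a centre. Hence for almost every $x$ the line $\ell_x$ avoids them and reaches a leaf. We identify a node $\Delta$ with the set $\{x:\ell_x\in\Delta\}$.

\subsection*{Conclusion}
Let $G$ range over the dyadic intervals of generations with $2\le|G|\le2N$, and let $G^-,G^+$ be the lower and upper halves of $G$. Let $S$ range over the discs of generation $\min G^+$. Let $X^-=X^-_{G,S}$ be the union of the $X_B$ over the predecessors of $S$ with generation in $G^-$. Let $X^+=X^+_{G,S}$ be the union of the $X_B$ with generation in $G^+$ such that $B=S$ or $S$ is a predecessor of $B$. Two distinct discs with intersecting squares occur in exactly one such pair of families. Therefore
\[
\|\cL'^*g\|_2^2\le\sum_B\|F_{X_B}\|_2^2+2\sum_{G,S}\inn{F_{X^-}}{F'_{X^+}} .
\]
The first sum is $O(\log N)$ by \eqref{single}. Using the tree of $S$, and writing $\Delta^*$ for the sibling of $\Delta$, we have
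\begin{equation}\label{expand}
\inn{F_{X^-}}{F'_{X^+}}=\sum_{\Delta\ne\text{root}}\inn{F_{X^-\cap\Delta^*}}{F'_{X^+\cap\Delta}}+\sum_{\Delta\text{ a leaf}}\inn{F_{X^-\cap\Delta}}{F'_{X^+\cap\Delta}} .
\end{equation}

Consider the first sum, and fix $|G|$ and the depth of $\Delta$. The sets $X^+\cap\Delta$ are then disjoint as $G,S,\Delta$ vary. For each $G$ the squares $R_S$ are disjoint, and for each $S$ the nodes $\Delta^*$ are disjoint. Let $Z_G$ be the union of all $X_B$ with generation in $G^-$. By positivity,
\[
\sum_{G,S,\Delta}\|F_{X^-\cap\Delta^*}\|_{L^2(R_S)}^2\le\sum_G\|F_{Z_G}\|_2^2\le\|\cL\|^2 .
\]
Lemma \ref{sep} and the Cauchy--Schwarz inequality bound these terms by $C\log N\,\|\cL\|$. There are $O((\log N)^2)$ choices of $|G|$ and the depth.

In the second sum in \eqref{expand}, each set $X^-\cap\Delta$ lies in a single $X_B$, and $F'_{X^+\cap\Delta}$ is supported in $R_S$. For fixed $|G|$,
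\[
\sum_{G,S,\Delta}\|F_{X^-\cap\Delta}\|_{L^2(R_S)}^2\le\sum_B\|F_{X_B}\|_2^2\lc\log N,\qquad\sum_{G,S,\Delta}\|F'_{X^+\cap\Delta}\|_2^2\le\|\cL\|^2 .
\]
So the leaves contribute $O((\log N)^{3/2}\|\cL\|)$ in all. We have shown that
\[
\|\cL'\|^2\lc\log N+(\log N)^3\|\cL\| .
\]
With \eqref{trim} this gives $\|\cL\|\lc(\log N)^3$. \qed

\section{Proof of Proposition \ref{moments}}\label{secmoments}

By monotone convergence we may assume that there are finitely many cubes, all with $\mu(Q)>0$. The function $W=2^{-2s}\sum_Q\one_{600B_Q}$ has integral $O(1)$, so $|\{W>\beta\}|\lc\beta^{-1}$. Cubes with $200B_Q\subset\{W>\beta\}$ do not affect $U_sh$ outside this set, and we discard them.

Let $Q$ be a remaining cube. If $Q'$ is at least as large and $200B_{Q'}$ meets $200B_Q$, then $600B_{Q'}\supset200B_Q$. There are thus at most $2^{2s}\beta$ such $Q'$, including $Q$. Proceeding from large cubes to small ones, we can colour the cubes with at most $2^{2s}\beta$ colours, so that the balls $200B_Q$ of any one colour are disjoint.

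Choose a colour uniformly at random. In each cube $Q$ of that colour choose a point $y$ with law $\mu|_Q/\mu(Q)$, and take the disc $B(y,2^j)$. Let $a(x)$ be the average of $|h|$ over the diameter through $x$ of the chosen disc containing $x$, and $0$ if there is none. Since $\mu(Q)\lc2^{2j-2s}$,
\[
U_sh(x)\lc\beta^{1/q}\big(\mathbb E\,a(x)^q\big)^{1/q}\le\beta^{1/2}\sum_{k\ge1}2^{-k/q}a_k(x).
\]
Here $a_k(x)$ is the value at $2^{-k}$ of the decreasing rearrangement of the random variable $a(x)$.

Repeat the experiment $N=2^k$ times independently. Almost surely the resulting family of discs satisfies the hypotheses of Theorem \ref{pencils}. If $a_k(x)>\alpha$, then $\cM h(x)>\alpha$ with probability at least $1-(1-1/N)^N\ge1/2$. By Fubini's theorem and Theorem \ref{pencils}, $\|a_k\|_{L^{p,\infty}}\lc k^3$. Since $L^{p,\infty}$ is normable, we can sum to obtain $\|U_sh\|_{L^{p,\infty}}\lc\beta^{1/2}$ for the remaining cubes. Hence $|\{U_sh>\beta\}|\lc\beta^{-p/2}\le\beta^{-1}$. \qed

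\section{Examples}\label{examples}

\subsection{\it The symbols}
Let $K$ be a nonzero kernel satisfying \eqref{size} that is continuous and homogeneous of degree $-d$. After multiplication by a constant, $\operatorname{Re}K\ge c|x|^{-d}$ on an open cone. For large $R$ take
\[
f=\one_{B(0,1)},\qquad a_1(z)=(1+|z|)^{-1}\one_{B(0,3R)}(z),\qquad a_i=\one_{B(0,3R)}\quad(i\ge2),
\]
and take $r_1=1$, $r_2=3R$. For $R\le|x|\le2R$ in a slightly smaller cone, $|T[a_1,\dots,a_n]f(x)|\ge cR^{-d-1}\log R$. So an inequality of the form \eqref{mainineq}, with $X_1=L^{p_1,q}$, forces
\[
R^{d/p_1-1}\log R\lc\|a_1\|_{L^{p_1,q}}.
\]
The right side is comparable to $R^{d/p_1-1}$ if $p_1<d$, and to $(\log R)^{1/q}$ if $p_1=d$. Thus $p_1<d$ is impossible, and $p_1=d$ requires $q\le1$.

\subsection{\it The constant}
Let $\eps$ be small, $N=\lfloor1/\eps\rfloor$, and let $D\in[N^2,2N^2]$ be a power of two. Take a normalized Rudin--Shapiro polynomial $P(u)=D^{-1/2}\sum_{0\le m<D}\pm e^{2\pi imu}$. It satisfies $|P|\le\sqrt2$ and $\int_0^1|P|^2=1$, so $|P|\ge1/2$ on at least $3/8$ of each period. Put
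\[
H(x)=|x|^{-d}\big(\psi(2^{-N}x)-\psi(x)\big),\qquad K(x)=P(x_1)H(x),
\]
where $\psi$ is a smooth radial cutoff equal to $1$ near the origin. Then $\int H\approx\|H\|_1\approx N$ and $|\widehat H(\xi)|\lc\min(N,|\xi|^{-2})$. Hence $\|\widehat K\|_\infty\lc ND^{-1/2}\le1$.

Moreover $|K|\lc|x|^{-d}$, $|\nabla K|\lc D2^N|x|^{-d-1}$ and $(D2^N)^\eps\lc1$. It follows that
\[
|K(x+v)-K(x)|\lc|v|^\eps|x|^{-d-\eps},\qquad|v|<|x|/2 .
\]
So $K$ satisfies \eqref{size} and \eqref{reg}, and even the stronger hypotheses of \cite{S2}, with $A\lc1$.

Let $\mu$ be surface measure on the hyperplanes $y_1\in\mathbb Z$. By Poisson summation,
\[
K*\mu(x)=P(x_1)\,H*\mu(x)=P(x_1)\Big(\int H+O(1)\Big).
\]
Restrict $\mu$ to a very large ball and mollify it. This shows that convolution with $K$, which is the case $a_i=1$, has weak type $(1,1)$ norm at least $cN\approx\eps^{-1}$.

\section{Open problems}\label{open}

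\subsection{\it High order in higher dimensions}
Does \eqref{mainineq} hold when $d\ge3$ and $\sum1/p_i>1$? To see the difficulty, let $f$ be the indicator of a ball, and let every $a_i$ be the average of $|h|$ at scale $\delta$. Then \eqref{mainineq} bounds the Nikodym maximal function of $h$ over $1\times\delta$ tubes, locally in $L^{nd/(n+d),\infty}$, by $C_n\delta^{-(d-1)/n}\|h\|_{L^{d,1}}$. Letting $n\to\infty$ and interpolating with the trivial bounds gives the Nikodym maximal conjecture.

The ingredient missing from our proof is a version of Theorem \ref{pencils} in $\R^d$ with a bound $O_\eta(N^\eta)$ for every $\eta>0$. We do not know whether this follows from the Nikodym conjecture, since the segments have no width.

\subsection{\it The logarithm}
For $N$ fixed directions the sharp weak type $(2,2)$ bound is $(\log N)^{1/2}$ \cite{Ka}. Is this also the right growth in Theorem \ref{pencils} for $p=2$?

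\subsection{\it Maximal truncations}
Does \eqref{mainineq} remain true for unbounded symbols if the supremum over $r_1,r_2$ is taken inside the norm? For $n=1$ and bounded symbols see \cite{BKS}.

\end{document}
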